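# Soliton resolution for energy-critical wave maps into spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for wave maps $\mathbb R^{1+2}\to\mathbb S^d$, $d\ge2$, whose data are smooth and constant outside a compact set. We assume no symmetry and no restriction on the energy. The result covers finite time blow-up and global solutions, and it holds along every sequence of times.

## 1. The result

A wave map is a solution, with values in $\mathbb S^d\subset\mathbb R^{d+1}$, of
$$\Box\phi=-(\partial^\alpha\phi\cdot\partial_\alpha\phi)\phi,\qquad \Box=-\partial_t^2+\Delta,\qquad (t,x)\in\mathbb R^{1+2}.$$
Write $\partial\phi=(\partial_t\phi,\nabla\phi)$ and $e=\frac12|\partial\phi|^2$. A wave map is *classical* if it is smooth and its data equal $(p,0)$, with $p$ constant, outside a compact set.

A *soliton* of velocity $\ell$, $|\ell|<1$, is a nonconstant smooth finite energy wave map $Q$ with $(\partial_t+\ell\cdot\nabla)Q=0$. It is a Lorentz transform of a harmonic two-sphere. The energy $m(Q)$ of that sphere is the *mass* of $Q$, and it lies in $4\pi\mathbb N$ [B]. The energy of $Q$ is $m(Q)(1-|\ell|^2)^{-1/2}$. Put
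$$Q[y,\lambda](x)=\lambda^{-1}(\partial Q)\big(0,(x-y)/\lambda\big).$$
Sequences $(x_n,\lambda_n)$ and $(x_n',\lambda_n')$ are *orthogonal* if
$$\frac{\lambda_n}{\lambda_n'}+\frac{\lambda_n'}{\lambda_n}+\frac{|x_n-x_n'|^2}{\lambda_n\lambda_n'}\to\infty .$$

**Theorem 1.** Let $\phi$ be a classical wave map with maximal time of existence $T_+$. There is a radiation term $F(t)$, depending only on $\phi$, such that **every** sequence $t_n\uparrow T_+$ has a subsequence along which
$$\Big\|\partial\phi(t_n)-F(t_n)-\sum_{j=1}^JQ_j[x_n^j,\lambda_n^j]\Big\|_{L^2(\mathbb R^2)}\to0 .$$
Here the $Q_j$ are solitons, with velocities $\ell_j$, and their parameters are pairwise orthogonal. Moreover:

1. If $T_+<\infty$, then $\phi$ extends smoothly to $t=T_+$ away from finitely many points $z_i$, and $F=\partial\phi(T_+)$. Each soliton belongs to one $z_i$, in the sense that $(x_n^j-z_i)/(t_n-T_+)\to\ell_j$ and $\lambda_n^j/(T_+-t_n)\to0$. The total mass at $z_i$ is positive and independent of the sequence.
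2. If $T_+=\infty$, then $F(t)=\partial w(t)$ for a finite energy solution of $\Box w=0$. Also $x_n^j/t_n\to\ell_j$ and $\lambda_n^j/t_n\to0$. The total mass, possibly zero, is independent of the sequence.

In particular, the distance from $\partial\phi(t)-F(t)$ to the set of decoupled sums of solitons tends to zero as $t\to T_+$. This is the form of continuous-in-time resolution proved for the harmonic map heat flow by Jendrej, Lawrie and Schlag [JLS]. We do not claim that the individual profiles or velocities are independent of the sequence. Uniqueness of profiles fails in related problems [EM, CHS].

### Previous results

Without symmetry, the best results known to us are the following.

- Sterbenz and Tataru [ST1, ST2] extract one soliton along one sequence of times.
- Grinis [G] shows, along one sequence of times, that all energy strictly inside the light cone is carried by solitons. Concentration on the cone itself is left open.
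- Duyckaerts, Jia, Kenig and Merle [DJKM2] prove resolution for finite time blow-up into $\mathbb S^2$ with energy slightly above $4\pi$. They state the exclusion of concentration on the cone at general energy as an open question.

For equivariant maps, sequential resolution is due to Côte [C] and Jia–Kenig [JK]. Resolution for all times is due to Duyckaerts–Kenig–Martel–Merle [DKMM] and Jendrej–Lawrie [JL]. For the nonradial energy-critical semilinear equation, sequential resolution is proved in [DJKM1].

Three things are new here, all at arbitrary energy and without symmetry:

- No energy concentrates on the light cone at a blow-up point.
- A global solution scatters to a free wave away from its solitons.
- The decomposition holds at all times. This requires excluding collisions of solitons.

### Method and credits

Section 3 shows that every limit at the scale of the light cone is self-similar. It uses the hyperbolic energy of Grillakis, Tao and Sterbenz–Tataru, together with Grinis's quantization. Section 4 treats the cone. A Lorentz boost makes each short arc of outgoing energy small, so the small energy channel argument of [DJKM2] applies to it.

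Sections 5 and 6 exclude collisions that emit no radiation, the obstacle also faced in [DKMM, JL]. We describe the far field of such a collision using the Radon transform. We deduce that the errors in a localized hyperbolic energy are summable. The last step is modelled on Sundman's inequality in celestial mechanics. Section 7 descends through the scales.

Subsequences are not relabelled. Constants may depend on $d$ and on the energy bound.

## 2. Preliminaries

Let $(r,\theta)$ be polar coordinates and $\mathcal C=\{r\le t\}$. Put
$$u=t-r,\quad \rho=\sqrt{t^2-r^2},\quad L=\partial_t+\partial_r,\quad S=t\partial_t+x\cdot\nabla,\quad f=\tfrac12\big(|L\phi|^2+r^{-2}|\partial_\theta\phi|^2\big).$$
The energy flux through a cone $u=\text{const}$ is $\int f\,r\,d\theta\,dt$. The stress-energy tensor
$$T_{\alpha\beta}=\partial_\alpha\phi\cdot\partial_\beta\phi-\tfrac12g_{\alpha\beta}\,\partial^\gamma\phi\cdot\partial_\gamma\phi,$$
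with $g$ the Minkowski metric, is divergence free. Hence, for a vector field $X$ and up to boundary terms,
$$\frac d{dt}\int T(\partial_t,X)\,dx=-\int T_{\alpha\beta}\,\partial^\alpha X^\beta\,dx. \tag{2.1}$$
We have
$$T(\partial_t,S)=te+(x\cdot\nabla\phi)\cdot\partial_t\phi=ue+rf. \tag{2.2}$$
For $X=\chi(x/t)S/\rho$,
$$T_{\alpha\beta}\partial^\alpha X^\beta=\chi\rho^{-3}|S\phi|^2+\rho^{-1}S\phi\cdot\partial^\alpha\chi\,\partial_\alpha\phi. \tag{2.3}$$
We use finite speed of propagation and the local energy inequality freely.

**Cutting.** Two sphere-valued data sets can be joined across an annulus as follows. Interpolate with a cutoff, project the position to the sphere from a point of $B_{1/2}\subset\mathbb R^{d+1}$, and project the velocity to the tangent space. Since $d\ge2$, averaging over the centre of projection [HL] gives a smooth result with energy at most a constant times that of the interpolant. Nothing changes where the two data sets agree.

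By Poincaré's inequality we can therefore *cut* data in an annulus of fixed shape: keep them on one side and make them constant on the other. The cost is at most a constant times the energy in the annulus.

### Known results

Below, $\psi_k$ and $\psi_{<k}$ denote Littlewood–Paley pieces.

**(K1) Small energy theory** ([T], proof of the main theorem; see also [DJKM2, §§2–3]). There is $\delta_0>0$ with the following property. Let classical data satisfy $\|\partial\psi(t_0)\|_2\le\varepsilon$, with $\varepsilon$ small. Put
$$c_k=\sum_j2^{-\delta_0|j-k|}\|\partial\psi_j(t_0)\|_2 .$$
Then $\psi$ is global and $\|\partial\psi_k\|_{L^\infty L^2}\lesssim c_k$. Define matrices by
$$U_{\le k}=U_{\le k-1}(I+B_k),\qquad B_k=\psi_{<k}\psi_k^{\sf T}-\psi_k\psi_{<k}^{\sf T},\qquad U_{\le-\infty}=I .$$
If $w_k$ is the free wave with the same data at $t_0$ as $U_{\le k-10}\psi_k$, then
$$\|\partial(U_{\le k-10}\psi_k-w_k)\|_{L^\infty L^2}\lesssim\varepsilon c_k .$$
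Also $\psi_k\in L_t^qL_x^\infty$ for some finite $q$ [ST1].

Tao starts the product at a very negative index. We may send this index to $-\infty$, because $(c_k)\in\ell^1$ for classical data.

**(K2) Compactness** ([ST2, Proposition 5.1], in the form [G, Lemma 2.3]). Let smooth wave maps $\phi_n$ on $[-3,3]\times B_3$ have sufficiently small energy on each slice. Suppose $X\phi_n\to0$ in $L^2$ for a smooth timelike $X$. Then a subsequence converges in $C([-1,1];H^1\times L^2(B_1))$ to a wave map annihilated by $X$.

**(K3) Extension** ([ST2, §6.1], [G, §3.2]). Let a smooth wave map on $\mathcal C\cap\{1\le t\le2\tau\}$ have small flux $\kappa$ through $\partial\mathcal C$. Then it agrees on $\mathcal C\cap\{1\le t\le\tau\}$ with a classical wave map on $[1,\tau]\times\mathbb R^2$ whose energy outside $\mathcal C$ is $O(\kappa)$.

Grinis's theorem is stated as (K4) in Section 3.

### Linearization

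Fix $0<\sigma<\min(\delta_0,1/4)$ and put
$$\|h\|_{Y_R}=\big\|\min(1,R|\xi|)^\sigma\hat h\big\|_2,\qquad Y=Y_1=L^2+\dot H^\sigma,\qquad Y_\infty=L^2 .$$
These norms discount low frequencies. We use three standard facts, all uniform in $R$:

- $\|h\|_{L^2(B_R)}\lesssim\|h\|_{Y_R}\le\|h\|_2$.
- Indicators of discs are bounded multipliers on $Y_R$.
- $\|Vh\|_{Y_R}\lesssim(\|V\|_\infty+\|\nabla V\|_2)\|h\|_{Y_R}$.

**Lemma 2.** In (K1), put $U=\lim_{k\to\infty}U_{\le k}$ and $w=\sum w_k$. For all $t$ and all $R\in(0,\infty]$,
$$\|U\partial\psi(t)-\partial w(t)\|_{Y_R}\lesssim\varepsilon\|\partial\psi(t_0)\|_{Y_R},\qquad \|UU^{\sf T}-I\|_\infty+\|\nabla U(t)\|_2\lesssim\varepsilon .$$
Moreover, $U(t)\to I$ uniformly as $t\to\infty$. If two such maps agree at time $t$ outside $B_R$, their matrices satisfy $|U^1-U^2|(t,x)\lesssim\varepsilon$ for $|x|\ge3R/2$.

*Proof.* The matrix $B_k$ is antisymmetric, and
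$$\|B_k\|_\infty+2^k\|B_k\|_2+2^{-k}\|\partial B_k\|_\infty\lesssim c_k .$$
So all partial products are orthogonal up to $O(\varepsilon^2)$, and $\|\partial U_{\le k}\|_\infty\lesssim\varepsilon2^k$. The increment $U_k=U_{\le k-1}B_k$ has Fourier support in $|\xi|\le2^{k+3}$ and $L^2$ norm $O(2^{-k}c_k)$. This gives $\|\nabla U\|_2\lesssim\varepsilon$.

Now write
$$U\partial\psi-\partial w=\sum_k(U_{\le k-10}\partial\psi_k-\partial w_k)+\sum_kU_k\,\partial\psi_{<k+10}.$$
In the first sum, the $k$th term has frequency $\sim2^k$ and $L^2$ norm $O(\varepsilon c_k)$. In the second, it has frequency $\lesssim2^k$ and $L^2$ norm $O(c_k^2)$. Use orthogonality for the first sum and Cauchy–Schwarz for the second. Both are then bounded in $Y_R$ by
$$C\varepsilon\big\|\min(1,R2^k)^\sigma c_k\big\|_{\ell^2}\lesssim\varepsilon\|\partial\psi(t_0)\|_{Y_R}.$$

Each function $\|\psi_k(t)\|_\infty$ is Lipschitz and lies in $L^q_t$, so it tends to zero. Since $(c_k)\in\ell^1$, we get $U(t)\to I$.

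Finally, Poincaré's inequality gives $\|\psi^1(t)-\psi^2(t)\|_1\lesssim\varepsilon R^2$. For $|x|\ge3R/2$ it follows that $|B_k^1-B_k^2|\lesssim\varepsilon(2^kR)^2(1+2^kR)^{-3}$. Sum over $k$. ∎

**Lemma 3.** Let $\phi_n$ be smooth wave maps on $\{|x|+|t|<3\}$ with energy $O(\nu_n^2)$ at time $0$, where $\nu_n\to0$. Suppose $\|X\phi_n\|_{L^2}=o(\nu_n)$ for a smooth timelike $X$. Then, along a subsequence, $\partial\phi_n(0)/\nu_n\to\partial W(0)$ in $L^2(B_1)$, where $\Box W=XW=0$.

*Proof.* Cut in $2<r<3$ and apply Lemma 2. The resulting free waves, divided by $\nu_n$, have bounded energy, and their $X$-derivatives tend to zero on $\{|x|+|t|<2\}$. The operator $\Box+CX^2$ is elliptic there for large $C$. So a subsequence converges in $H^1_{\rm loc}$ modulo constants, and hence in local energy at time $0$. Finally, $U_n(0)$ converges locally in measure to a constant orthogonal matrix. ∎

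### Frames

Consider wave maps $\phi_n$ of bounded energy near time $t_n$. A *frame* is a sequence $(x_n,\lambda_n)$ with $\lambda_n\to0$. It is *stationary* if, for some constant timelike $X$,
$$X\big[\phi_n(t_n+\lambda_nt,\,x_n+\lambda_nx)\big]\to0\quad\text{in }L^2_{\rm loc}(\mathbb R^{1+2}).$$
In a stationary frame, a subsequence of the rescaled data converges to the data of a soliton or of a constant, locally strongly off a finite set. This follows from (K2), Hélein's regularity theorem, and the removable singularity theorem of Sacks and Uhlenbeck.

Suppose every frame has a stationary subsequence. Choose a subsequence and pairwise orthogonal frames $(x_n^j,\lambda_n^j)$, $1\le j\le J$, with nonconstant limits $Q_j$ and with $J$ maximal. This is possible because each $Q_j$ has energy at least $4\pi$. Then:

**(F)** A frame orthogonal to all chosen frames has a constant limit. In any frame, convergence is strong away from the limits of the rescaled centres $x_n^j$ with $\lambda_n^j\ll\lambda_n$.

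The first statement is maximality. For the second, consider a point of concentration and take the smallest nearby ball carrying a fixed small energy. By (K2), this defines a frame with nonconstant limit, which cannot be orthogonal to all chosen frames.

We will use the function
$$d_n(x)=\min\Big(\tfrac1{100},\ \min_j\big(|x-x_n^j|+\lambda_n^j\big)\Big).$$

## 3. The scale of the light cone

A *cone sequence* is a sequence of smooth wave maps on $\mathcal C\cap\{s_n\le t\le\tau_n\}$, where $s_n\to0$ and $\tau_n\to\infty$, with bounded energy and with flux through $\partial\mathcal C$ tending to zero. Along a subsequence, the energy of every section converges to the same number $\mathcal E$. The sequence is *self-similar* if $S\phi_n\to0$ in $L^2_{\rm loc}(\operatorname{int}\mathcal C)$.

**(K4) Quantization** ([G, Theorem 1.2 and Lemma 3.6]). A self-similar cone sequence has a subsequence with the following property. There are finitely many rays $x=t\ell_i$, possibly none, and masses $m_i\in4\pi\mathbb N$ such that, on each open section,
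$$e_n\,dx\rightharpoonup\sum_i\frac{m_i}{\sqrt{1-|\ell_i|^2}}\,\delta_{t\ell_i},\qquad T(\partial_t,S/\rho)\,dx\rightharpoonup\sum_im_i\,\delta_{t\ell_i}.$$

Grinis proves convergence off the rays and, along one sequence of times, a decomposition into solitons of velocity $\ell_i$ near the $i$th ray. Local conservation of energy and momentum then gives the displayed limits at all times. The rates in his hypotheses can be met by letting his parameters tend to zero slowly. By (2.3), his lower bound on the interior energy holds unless that energy tends to zero.

Fix $\eta\in C_c^\infty(1,2)$ with $\eta\ge0$ and $\int\eta=1$. Define the averaged hyperbolic energy
$$\mathcal M[\phi](R)=\int\eta(s)\int_{r<Rs}T(\partial_t,S/\rho)(Rs,x)\,dx\,ds .$$

**Lemma 4.** Along a subsequence of any cone sequence, $\mathcal M[\phi_n]$ converges locally uniformly to a nonincreasing function $\mathcal M\le\mathcal E$. Moreover:

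1. For each $t>0$, $\ \limsup_n\int_{0<u<\delta}f_n(t)\,dx\lesssim_t\delta^{1/2}$.
2. If $\mathcal M$ is constant, the sequence is self-similar and $\mathcal M=\sum m_i$.
3. $\mathcal M(\infty)\in4\pi\mathbb Z$.

*Proof.* Let $\rho_\delta=\sqrt{(t+\delta)^2-r^2}$ and $X_\delta=(S+\delta\partial_t)/\rho_\delta$. Put
$$H_\delta(t)=\int_{r<t}T(\partial_t,X_\delta)\,dx=\int_{r<t}\frac{(u+\delta)e+rf}{\rho_\delta}\,dx .$$
By (2.3) and the vanishing of the flux, for fixed $\delta>0$ and $t_1<t_2$,
$$H_\delta(t_1)-H_\delta(t_2)=\int_{t_1}^{t_2}\!\!\int_{r<t}\rho_\delta^{-1}|X_\delta\phi_n|^2+o(1). \tag{3.1}$$
Since $X_\delta=\partial_t$ at the origin, letting $t_1\to0$ gives $\limsup_nH_\delta(t)\le\mathcal E$. This implies (1).

Every cone $u=\text{const}$ carries bounded flux. So the region $u<\delta'$ contributes $O((\delta+\delta')^{1/2})$ to the time averages of $H_\delta$, for all $\delta\ge0$. These averages therefore converge to $\mathcal M[\phi_n]$ as $\delta\to0$, uniformly in $n$. They are equicontinuous in $R$, because $\eta$ is smooth.

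Averaging (3.1) now gives monotonicity, the bound by $\mathcal E$, and self-similarity when $\mathcal M$ is constant. Together with (K4), this proves (2). For (3), apply (2) to $\phi_n(R_n\cdot)$, with $R_n\to\infty$ slowly. ∎

We now fix one wave map $\phi$ of bounded energy, in one of two situations.

- *Blow-up case:* $\phi$ is smooth on $\mathcal C\cap\{0<t\le1\}$, and we let $t\to0$.
- *Global case:* $\phi$ is classical for large $t$ and equals $p$ for $u\le1$, and we let $t\to\infty$.

In both cases the total flux is finite. So the rescalings $\phi(t_n\cdot)$ form a cone sequence whenever $t_n$ tends to the relevant end.

**Proposition 5.** $\mathcal M[\phi](R)$ converges to some $M\in4\pi\mathbb Z$. Every sequence $\phi(t_n\cdot)$ is self-similar, with $\sum m_i=M$.

*Proof.* Suppose the limit does not exist. Choose $a<b$ between the lower and upper limits, with $a\notin4\pi\mathbb Z$. There are $R_n<R_n'$, tending to the relevant end, such that $\mathcal M[\phi]$ equals $a$ at $R_n$, equals $b$ at $R_n'$, and is at least $a$ in between.

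Apply Lemma 4 to $\phi(R_n\cdot)$. The limit is nonincreasing, so $R_n'/R_n\to\infty$ and $\mathcal M=a$ on $[1,\infty)$. This contradicts Lemma 4(3). The remaining statements follow from Lemma 4(2). ∎

Since $m_i\ge4\pi$, the energy bound gives a fixed $\gamma<1$ such that all rays have $|\ell_i|<\gamma$. Thus, for every $\delta>0$,
$$\int_{\gamma t\le r\le(1-\delta)t}e(t)\,dx\to0. \tag{3.2}$$

## 4. Energy near the light cone

The next lemma is a version of [DJKM2, Theorem 1.1].

**Lemma 6.** For every $\kappa>0$ there is $\kappa'>0$ with the following property. If a classical wave map has energy at most $\varepsilon^2\le\kappa'$, and
$$\int\big(f+1_{|r-1|>\kappa'}\,e\big)(1,x)\,dx\le\kappa'\varepsilon^2,$$
then its energy in $u>1/200$ is at most $\kappa\varepsilon^2$ for all $t\ge1$.

*Proof.* Argue by contradiction, apply Lemma 2, and divide by $\varepsilon$. We obtain free waves $w_k$ of bounded energy such that, at time $1$, $\int f\to0$ and the energy concentrates on $r=1$. It suffices to show that their energy in $u>1/200$ tends to zero uniformly for $t\ge1$.

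Fix $\delta>0$. The data tend weakly to zero. After subtracting constants and changing them by $o(1)$ in energy, we may assume that they are supported in $r\le1+\delta$ and that the velocities have mean zero. They then tend to zero in $L^2\times\dot H^{-1}$, so $\sup_t\|w_k(t)\|_2\to0$.

For a free wave, $\int\big(T(\partial_t,S)+\frac12w\cdot\partial_tw\big)dx$ is conserved. By (2.2), $\int(ue+rf)\,dx=o(1)$ uniformly in $t\ge1$. Since $u\ge-\delta$ on the support, the energy in $u>1/200$ is $O(\delta)+o(1)$. ∎

Recall Friedlander's radiation field [F]. For a finite energy free wave $w$, the function $r^{1/2}\partial_tw(t)$ of $(u,\theta)$ converges in $L^2(du\,d\theta)$ as $t\to\infty$, and $\int f\,dx\to0$. Every element of $L^2(\mathbb R\times\mathbb S^1)$ arises in this way, and its squared norm is the energy.

**Proposition 7.** Let $\phi_n$ be a self-similar cone sequence whose rays have $|\ell_i|<\gamma$. Let $\tau_n'=o(\tau_n)$ and $\kappa>0$. There is $\delta\in(0,1-\gamma)$ such that, along a subsequence, the flux through $\{u=\delta,\ 1\le t\le\tau_n'\}$ is at most $\kappa$.

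For rescalings in the global case we may take $\tau_n'=\infty$. In that case, for each $n$ in the subsequence there is also $G_n$ with
$$\limsup_{\lambda\to\infty}\frac1\lambda\int_\lambda^{2\lambda}\big\|r^{1/2}\partial_t\phi_n(t)-G_n\big\|^2_{L^2((0,\delta)\times\mathbb S^1)}\,dt\le\kappa. \tag{4.1}$$

*Proof.* By (K4) and Lemma 4(1), the energy in $\gamma t<r<t$ concentrates on $r=t$, and $\int f_n\to0$ in this region. Let $\nu$ be the limiting angular distribution of that energy.

For a constant vector field $X_0$ and a function $\zeta(\theta)$, we have $T(X_0,\nabla\zeta)=O(\sqrt{ef})$. Hence the current $\zeta\,T(X_0,\cdot)$ is conserved in the limit. In particular, $\nu$ is independent of $t$. On the slices of a frame boosted with rapidity $y$ in the direction $\theta=0$, the corresponding distribution is $(\cosh y-\sinh y\cos\theta)\,\nu$.

*Step 1: boosting an arc.* Take $\Lambda=e^y$ large and $\delta=1/(100\Lambda)$. Primes denote boosted coordinates, so
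$$t'-x_1'=\Lambda(t-x_1),\qquad t'+x_1'=\Lambda^{-1}(t+x_1).$$
Null directions transform by $\tan(\theta'/2)=\Lambda\tan(\theta/2)$. Let $\Sigma$ and $\Sigma_0$ be the arcs of directions corresponding to $|\theta'|\le\pi/2$ and $|\theta'|\le\pi/4$. Both have length comparable to $1/\Lambda$.

On $\Sigma$ we have $\cosh y-\sinh y\cos\theta\le2/\Lambda$. All rays lie in $x_1'<0$. So the boosted energy of the half disc $\{t'=1,\ r'\le1,\ x_1'\ge0\}$ is at most $2\nu(\Sigma)/\Lambda+o(1)$.

The boosted maps form a cone sequence. Extend them outside $\mathcal C$ for $1\le t'\le\tau_n/(2\Lambda)$ by (K3), or by the constant $p$ in the global case. The exterior energy is $o(1)$.

At $t'=1$, reflect the data from $x_1'>0$ evenly to $x_1'<0$. Join the reflected data to the original ones across $1<r'<1.1$, and smooth along $x_1'=0$. The joining and smoothing cost $o(1)$. We obtain classical data that agree with $\phi_n$ on $\{x_1'>1/4\}\cup\{r'>1.1\}$. For large $n$ their energy is at most
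$$\varepsilon_\Sigma^2=4\Lambda^{-1}\big(\nu(\Sigma)+\Lambda^{-1}\big).$$
Let $\psi_n$ be the resulting global wave map. Given $\kappa_1>0$, Lemma 6 applies when $\Lambda$, and then $n$, are large. So the energy of $\psi_n$ in $u'>1/200$ is at most $\kappa_1\varepsilon_\Sigma^2$ for all $t'\ge1$.

*Step 2: the flux through a sector.* A point with $0\le u\le\delta$ and $\theta\in\Sigma_0$ has boosted coordinates
$$u(\cosh y,-\sinh y,0)+s(1,\omega'),\qquad |\omega'|=1,\quad|\arg\omega'|\le\pi/4 .$$
Hence $t'-\omega'\cdot x'\le1/100$. If $t'\ge1$, its backward cone meets $t'=1$ inside the half plane $\omega'\cdot x'\ge0.99$. The data are unchanged there, so $\psi_n=\phi_n$ near the point.

If moreover $u=\delta$, then $|x'|\le s$, so $u'\ge\delta\cosh y\ge1/200$. Apply the energy identity for $\psi_n$ on $\{u\ge\delta\}\cap\{u'\ge1/200\}$. It shows that the boosted flux through $\{u=\delta,\ \theta\in\Sigma_0,\ t'\ge1\}$ is at most $\kappa_1\varepsilon_\Sigma^2$. The vector $\Lambda\partial_{t'}-\partial_t$ is future causal, so the unboosted flux is at most $\Lambda\kappa_1\varepsilon_\Sigma^2$.

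*Step 3: summation.* Cover the circle by $O(\Lambda)$ rotated copies of $\Sigma_0$ such that the corresponding copies of $\Sigma$ have bounded overlap. Then $\sum\varepsilon_\Sigma^2\lesssim1/\Lambda$. So the flux through $u=\delta$ for $2\Lambda\le t\le\tau_n'$ is $O(\kappa_1)$. For $1\le t\le2\Lambda$ it is $o(1)$, since that part of the surface stays away from the rays and from $\partial\mathcal C$. This proves the first assertion.

In the global case fix a large $n$. By Lemma 2, for large $t'$ the map $\psi_n$ is within $O(\varepsilon_\Sigma^2)$ of a free wave, in the boosted energy norm. For large $\lambda$, the part of the sector with $\lambda<t<2\lambda$ occupies a $t'$-interval of length $O(\lambda/\Lambda)$. Also $|\partial_th|\lesssim\Lambda|\partial'h|$ for any $h$.

On each sector, define $G_n$ to be the radiation field of this free wave. The left side of (4.1) is then $O\big(\sum\Lambda\varepsilon_\Sigma^4\big)=O(1/\Lambda)$. ∎

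**Proposition 8.** In the blow-up case, $\int_{\gamma t<r<t}e(t)\,dx\to0$. In the global case there is a finite energy free wave $w$ with $\|\partial\phi(t)-\partial w(t)\|_{L^2(r>\gamma t)}\to0$.

*Proof. Blow-up case.* Given $t_n\to0$, choose $b_n\to0$ so slowly that $b_n/t_n\to\infty$ and the energy at time $b_n$ in $0<u<t_n$ tends to zero. Apply Proposition 7 to $\phi(t_n\cdot)$, with $\tau_n=\sqrt{b_n}/t_n$ and $\tau_n'=b_n/t_n$.

The energy at time $t_n$ in $0<u<\delta t_n$ is at most the energy in the same layer at time $b_n$, plus the flux through $u=\delta t_n$. So it is at most $\kappa+o(1)$. Combine this with (3.2).

*Global case.* By (2.3), $\int T(\partial_t,S/\rho)\,dx$ is bounded and $\iint\rho^{-3}|S\phi|^2<\infty$. Fix $R$, and note that $S=rL+u\partial_t$. On the layer $1\le u\le R$ we obtain
$$\int f(t)\,dx=O(t^{-1/2}),\qquad\int_\lambda^{2\lambda}\!\!\int|L\phi|^2=O(\lambda^{-1/2}),\qquad\iint f<\infty .$$
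The last bound comes from the flux. Since $|\Box\phi|\lesssim f+|L\phi|\sqrt e$, the function $r^{-1/2}\Box\phi$ is integrable on the layer.

The function $\Phi=r^{1/2}(\phi-p)$ is bounded in $L^2((0,R)\times\mathbb S^1)$ and satisfies
$$L(\partial_t-\partial_r)\Phi=r^{-2}\big(\partial_\theta^2+\tfrac14\big)\Phi-r^{1/2}\Box\phi .$$
Integrating along $L$, we see that $r^{1/2}\partial_t\phi(t)$ converges weakly in $L^2((0,R)\times\mathbb S^1)$, for every $R$. The limit $G$ lies in $L^2(\mathbb R\times\mathbb S^1)$.

The squared norm of $r^{1/2}\partial_t\phi(t)$ on the layer equals, up to $o(1)$, the energy in $u<R$. That energy is nonincreasing. So $\|r^{1/2}\partial_t\phi(t)-G\|_{L^2((0,R)\times\mathbb S^1)}$ has a limit. Apply (4.1) to $\phi(t_n\cdot)$, with $\delta t_n\ge R$. It shows that the limit is at most $2\sqrt\kappa$, hence zero.

Let $w$ have radiation field $G$. Then $\partial\phi-\partial w\to0$ in $L^2(u<R)$ for every $R$. The flux bound in Proposition 7 and (3.2) give
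$$\limsup_{t\to\infty}\int_{r>\gamma t}e(t)\,dx\le\|G\|_2^2 .$$
So the energy in $\{r>\gamma t,\ u>R\}$ is asymptotically small when $R$ is large. The same holds for $w$. ∎

## 5. The field outside a concentrated cluster

We first show that a small field near a cluster is controlled by the field further out and by $S\phi$.

**Lemma 9.** Let $\phi_n$ be smooth wave maps of bounded energy on $\Omega=\{\frac12\le t\le4,\ r\le t/2\}$, whose energy tends to zero locally uniformly away from $r=0$. Suppose
$$\iint_\Omega|S\phi_n|^2+\sup_{1/2\le t\le4}\int_{t/4<r<t/2}e_n\,dx=O(\mu_n^2).$$
Then, for every $\delta>0$, $\ \sup_{1\le t\le2}\int_{\delta<r<t/2}e_n\,dx=O(\mu_n^2)$.

*Proof.* Suppose this fails for some small $\delta$, at times $t_n'$. By the Hardy–Littlewood maximal inequality there is $t_n$ within $\delta/10$ of $t_n'$ such that
$$\sup_{0<\lambda<1/4}\ \frac1\lambda\iint_{\Omega\cap\{|t-t_n|<\lambda\}}|S\phi_n|^2=O(\mu_n^2). \tag{5.1}$$
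At time $t_n$, the energy in $\delta/2<r<t_n/3$ is $\gg\mu_n^2$. In particular $\mu_n\to0$, so all frames at time $t_n$ have stationary subsequences. Choose the family $(x_n^j,\lambda_n^j,Q_j)$ as in (F). Then $x_n^j\to0$.

A nonconstant harmonic sphere is analytic, so its gradient has finite order of decay at infinity. We can therefore choose $\beta$ so large that no $Q_j$ has energy $O(|y|^{-2\beta})$ on $B(y,|y|/4)$ as $|y|\to\infty$. If $J\ge1$, take $\beta=\beta_0-1/(2J)$ with $\beta_0$ an integer. Put
$$\Pi_n(x)=\prod_j\big(|x-x_n^j|+\lambda_n^j\big)^\beta,\qquad E_n(x)=\int_{B(x,d_n(x)/2)}e_n(t_n).$$
Let $x_n$ maximize $\Pi_n^2E_n$ on $r\le2t_n/5$, and put $\nu_n^2=E_n(x_n)$. Then $\nu_n\gg\mu_n$.

*Case 1: $d_n(x_n)\gtrsim1$.* Then $\nu_n\to0$. By maximality, the energy is $O(\nu_n^2)$ on compact subsets of the punctured disc. Apply Lemma 3 locally, with $X=S$. It gives a nonzero limit of $\partial\phi_n(t_n)/\nu_n$, which is real analytic by ellipticity. This limit vanishes for $r>t/4$, a contradiction.

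*Case 2: $d_n(x_n)\to0$.* Work in the frame $(x_n,d_n(x_n))$. Let $\mathcal J\ne\emptyset$ be the set of $j$ whose rescaled centres and scales stay bounded, and let $y^j,l^j$ be their limits. By maximality, for $y$ away from the $y^j$,
$$\limsup_n\ \nu_n^{-2}E_n\big(x_n+d_n(x_n)y\big)\lesssim\prod_{j\in\mathcal J}\big(|y-y^j|+l^j\big)^{-2\beta}. \tag{5.2}$$
If some $l^j>0$, the limit in this frame is a translate and dilate of $Q_j$. Then (5.2) contradicts the choice of $\beta$.

Otherwise $\nu_n\to0$, by (F). Since $x_n\to0$, the direction of $S$ tends to $\partial_t$. By (5.1), (5.2) and Lemma 3, the normalized limit is the gradient of a nonconstant harmonic function $W$ on $\mathbb R^2\setminus\{y^j\}$. With $z=y_1+iy_2$, each component of $\partial_zW$ is holomorphic there.

At a point where $k$ of the $y^j$ coincide, (5.2) bounds $\partial_zW$ by $C|y-y^j|^{-1-\beta k}$. So it has a pole of order at most $\lfloor1+\beta k\rfloor=\beta_0k$. The total order of its poles is thus at most $\beta_0|\mathcal J|$. At infinity it decays with order at least $1+\beta|\mathcal J|>\beta_0|\mathcal J|$. Hence $\partial_zW=0$, a contradiction. ∎

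The next lemma identifies the field outside a cluster that does not radiate. Let $\mathsf C_k$ denote the Chebyshev polynomial of degree $k$.

**Lemma 10.** Let $\phi_n$ be classical wave maps on $[-\tau_n,\tau_n]\times\mathbb{R}^2$, with $\tau_n\to\infty$, and let $\mu_n\to0$. Assume:

- **(a)** For all $\tau,R>0$, uniformly in $|t|\le\tau$, we have $\int_{r>R}e_n(t)\to0$ and $\|1_{r>R}\,\partial\phi_n(t)\|_Y=O(\mu_n)$.
- **(b)** $\int_{r>\tau_n/2}e_n(\pm\tau_n)=o(\mu_n^2)$.
- **(c)** $\limsup_n\mu_n^{-1}\|1_{r>R}\,\partial\phi_n(0)\|_{Y_R}\lesssim R^{-7/8}$ for $R\le1$.
- **(d)** $\iint_{1<t<2,\ r<t/2}|S\phi_n|^2=O(\mu_n^2)$.

Then, along a subsequence, $1_{r>R}(\partial\phi_n/\mu_n-\partial W)\to0$ in $Y$ for every $R>0$, locally uniformly in $t$. The limit $W$ is smooth for $r>0$ and has the form
$$W=\sum_{k\ne0}\alpha_k\,\mathsf C_{|k|}(t/r)\,e^{ik\theta}. \tag{5.3}$$

*Proof. Step 1: the Radon transform.* Put $\mathcal Rh(s,\omega)=\partial_s\int_{x\cdot\omega=s}h$. By the Fourier slice theorem, $\mathcal R$ is bounded from $Y$ to
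$$Z=L^2\big(\mathbb S^1;\ \dot H^{-1/2}(\mathbb R)+\dot H^{\sigma-1/2}(\mathbb R)\big).$$
Because $\sigma>0$, smooth functions of $s$ that are constant near each end of $\mathbb R$ are bounded multipliers on $Z$. This is seen on the dual space $\dot H^{1/2}\cap\dot H^{1/2-\sigma}$, which embeds in $L^{1/\sigma}$.

For a free wave $w$, the distribution
$$\Gamma(q,\omega)=\mathcal R\big[\partial_tw(t)-\omega\cdot\nabla w(t)\big](q+t,\omega)$$
is independent of $t$. With $\mathcal H$ the Hilbert transform in $q$, Fourier inversion gives
$$\partial w(t,x)=c_0\int_{\mathbb S^1}(1,-\omega)\,(\mathcal H\Gamma)(x\cdot\omega-t,\omega)\,d\omega. \tag{5.4}$$
The right side defines a bounded map $Z\to Y$.

Fix $t_0$ and $R$, and let $D=\{r>R+|t-t_0|\}$. Cut $\phi_n$ at time $t_0$ in $R/2<r<R$, keeping the exterior. This gives a global wave map $\psi_n$ that equals $\phi_n$ on $D$. It has energy $o(1)$, and $\|\partial\psi_n(t_0)\|_Y=O(\mu_n)$. Let $w_n$ be the free wave of Lemma 2, divided by $\mu_n$. Then
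$$\sup_t\|U_n\partial\psi_n/\mu_n-\partial w_n\|_Y\to0 .$$

By (b), $1_D\,\partial w_n(\pm\tau_n)\to0$ in $Y$. Compute the corresponding $\Gamma_n$ at time $\tau_n$. Up to $o(1)$ in $Z$, it is supported in $q\le R-t_0$. Computing at time $-\tau_n$ gives the same statement with $q\ge-R-t_0$. Thus, for $g\in C_c^\infty(\mathbb R)$,
$$g\Gamma_n=\begin{cases}\Gamma_n+o(1)&\text{if }g=1\text{ near }[-t_0-R,\,-t_0+R],\\ o(1)&\text{if }g=0\text{ near that interval.}\end{cases} \tag{5.5}$$

*Step 2: compactness.* Fix $t_*$ and $R$. Carry out Step 1 with $t_0=t_*+2R$ and with $t_0=t_*-2R$, using superscripts $1$ and $2$. The two intervals in (5.5) are disjoint. So, for a suitable $g$,
$$\Gamma_n^1=g\,(\Gamma_n^1-\Gamma_n^2)+o(1).$$

Let $|t-t_*|\le R$. Both maps $\psi_n^1(t)$ and $\psi_n^2(t)$ equal $\phi_n(t)$ outside $B_{4R}$. By the last statement of Lemma 2 and the multiplier bound on $Y$, the difference $v_n=\partial w_n^1(t)-\partial w_n^2(t)$ satisfies $1_{r>8R}\,v_n\to0$ in $Y$. Therefore
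$$\partial w_n^1(t)=\mathcal K\big(1_{B_{8R}}v_n\big)+o(1)\quad\text{in }Y .$$
Here $\mathcal K$ forms $\Gamma$, multiplies by $g$, and applies (5.4). The function $1_{B_{8R}}v_n$ is bounded in $L^2$.

The kernel of $\mathcal K$ is a sum of principal value or finite part integrals
$$\int_{\mathbb S^1}h(y,\omega)\,\big((x-y)\cdot\omega\big)^{-k}d\omega,\qquad k=1,2,$$
with $h$ smooth. Measure the angle of $\omega$ from the direction of $x-y$. This shows that the kernel is smooth for $x\ne y$. For $|y|\le8R$ and $|x|\ge9R$, its $x$-derivatives of order $N$ are $O(|x|^{-1-N})$.

Functions with these bounds form a precompact set in $Y$, since their tails beyond radius $K$ have norm $O(K^{-\sigma})$. So $1_{r>9R}\,\partial w_n^1(t)$ is precompact in $Y$. The multipliers $U_n^1(t)^{-1}$ are bounded on $Y$, and along a subsequence they converge strongly to a constant orthogonal matrix. Hence $1_{r>9R}\,\partial\phi_n(t)/\mu_n$ is precompact in $Y$. The same argument allows $t$ to depend on $n$.

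Off the axis, $\Box\phi_n=O(\mu_n^2)$ in $L^\infty_{t,\rm loc}L^1_{x,\rm loc}$. This gives weak equicontinuity in $t$. We obtain the asserted convergence, with $\Box W=0$ for $r>0$. The kernel bounds show that $W$ is smooth there.

*Step 3: homogeneity.* Take $t_0=0$ and $R$ small in Step 1, and pass to a weak limit. After a constant rotation, we get a free wave $w$ with $\partial w=\partial W$ on $D$. Its $\Gamma$ is supported in $|q|\le R$. By (c), $\|\partial w(0)\|_{Y_R}\lesssim R^{-7/8}$.

Pair $(S+1)\partial W$ with a test function supported in $r>|t|$. For small $R$, (5.4) expresses the result as $\langle\Gamma,\zeta\rangle$, with $\zeta(q,\omega)$ smooth and independent of $R$. The distribution $\mathrm{p.v.}\,(x\cdot\omega-t)^{-1}$ is homogeneous of degree $-1$, so $\zeta(0,\omega)=0$. Cut $\zeta$ off at $|q|\sim R$ and rescale. This gives
$$|\langle\Gamma,\zeta\rangle|\lesssim R\,\|\partial w(0)\|_{Y_R}\lesssim R^{1/8}\to0 .$$

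So $SW$ equals a constant vector $c$ on $r>|t|$. Holmgren's theorem, applied across the timelike cones $r=\vartheta|t|$ with $0<\vartheta<1$, extends this to all $r>0$.

Now $W-c\log r$ is homogeneous of degree zero. Its $k$th angular mode is a smooth function $h(z)$ of $z=t/r$, and
$$(z^2-1)h''+zh'-k^2h=0 .$$
The solutions that are smooth at $z=\pm1$ are the multiples of $\mathsf C_{|k|}$.

*Step 4: $c=0$.* Along a subsequence, $\phi_n\to p\in\mathbb S^d$ in $L^2_{\rm loc}$. Since $\phi_n\cdot\partial\phi_n=0$, we have $c\perp p$.

Test the conservation law $\partial^\alpha(\phi_n\wedge\partial_\alpha\phi_n)=0$ against $\zeta=g(\rho)\chi(x/t)$. Here $0\le g\in C_c^\infty(1,3/2)$, and $\chi\in C_c^\infty(B_{1/2})$ is radial and equals $1$ near $0$. Near the axis the integrand involves only $\phi_n\wedge S\phi_n$. So by (d) we may divide by $\mu_n$ and pass to the limit:
$$0=p\wedge\iint\partial_\alpha W\,\partial^\alpha\zeta=-2\pi\,(p\wedge c)\int g .$$
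Thus $c=0$. ∎

## 6. No collisions without radiation

For a classical wave map define
$$A[\phi](R)=\sup_{|t|\le R}\int\min(r^2/R^2,1)\,e(t)\,dx .$$
Fix a radial $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. Put
$$I_R=\int\chi(x/R)\,r^2e\,dx,\qquad V_R=-2\int\chi(x/R)\,(x\cdot\nabla\phi)\cdot\partial_t\phi\,dx .$$
Let $\epsilon_R(t)$ be the energy in $R/4<r<R/2$. Since $T_{11}+T_{22}=|\partial_t\phi|^2$, identity (2.1) gives
$$I_R'=V_R+O(R\epsilon_R),\qquad V_R'=2\int\chi(x/R)|\partial_t\phi|^2dx+O(\epsilon_R). \tag{6.1}$$
For $|t|\le4R$ we have $\epsilon_R+R^{-2}I_R\lesssim A[\phi](4R)$. The first identity bounds the averages of $V_R$, and the second shows that $V_R$ is almost increasing. Hence
$$\sup_{|t|\le2R}|V_R|+\int_{-2R}^{2R}\!\int|\partial_t\phi|^2\lesssim R\,A[\phi](4R). \tag{6.2}$$

**Proposition 11.** Let $\phi_n$ be classical wave maps on time intervals that exhaust $\mathbb R$, with energies tending to $m$. Suppose $A[\phi_n](2^j)\to A_j$ for each $j\ge0$, and $A_j\to0$. Then $\partial_t\phi_n\to0$ in $L^2_{\rm loc}(\mathbb R^{1+2})$.

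*Proof.* By (6.2) it suffices to prove
$$A_j\lesssim2^{-3j/2}. \tag{6.3}$$

*Step 1: quantities at scale $2^j$.* Along a subsequence, the following limits in $n$ exist for all $t>0$ and $j\ge0$:
$$H(t)=\lim\int\chi(x/t)\,T(\partial_t,S/\rho)\,dx,\qquad E(t)=\lim\int\chi(x/t)\,e_n\,dx,$$
$$b_j=\lim\ 2^{-3j}\iint_{2^j<|t|<2^{j+1},\ r<|t|/2}|S\phi_n|^2,\qquad h_j=\lim\ \sup_{|t|\le2^j}\big\|1_{r>2^{j-3}}\,\partial\phi_n(t)\big\|^2_{Y_{2^j}},$$
$$k_j=\lim\ 2^{-2j}\iint_{2^j<|t|<2^{j+1},\ |t|/4<r<|t|/2}|S\phi_n|\,|\partial\phi_n| .$$
Put $N_j=b_j+h_j$. For a bounded sequence $(z_j)$ define the envelope
$$z_j^*=2^{-7j/4}+\sum_{i\ge0}2^{-7|i-j|/4}z_i .$$
By (6.2), $N_j\lesssim A_{j+2}$, so $N_j^*\lesssim A_j^*\to0$. By (2.2) and (6.2),
$$H(t)=m+O(A_j^*),\qquad E(t)=m+O(A_j^*)\qquad(2^j\le t\le2^{j+1}). \tag{6.4}$$

Let $j\to\infty$ along any sequence, and let $N_j^*\lesssim\mu_j^2\to0$. We claim that, if $n(j)$ grows fast enough, the maps $\phi_{n(j)}(2^j\cdot)$ satisfy the hypotheses of Lemma 10.

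- The first part of (a) follows from $A_j\to0$.
- The bounds $h_{j+i}\le2^{7|i|/4}N_j^*$ give (c). They also give the second part of (a) for small $|t|$, and in the region $r>|t|/4$.
- Lemma 9, applied on each dyadic time interval and in both time directions, gives the rest of (a).
- For (b), choose a scale $2^i$, with $i\ge2j$ and $A_i=o(\mu_j^2)$, before choosing $n(j)$.
- The bound on $b_j$ gives (d).

*Step 2: summation.* Take $\mu_j^2=N_j^*$. Every limit (5.3) satisfies $SW=0$, so
$$k_j=o(N_j^*). \tag{6.5}$$

Put $P_j=E(2^{j+1})-E(2^j)$. By (2.1), this is an integral over $t/4<r<t/2$, where the convergence is strong. Since $W$ is self-similar, $\int_{r<t}(1-\chi(x/t))\,e[W]\,dx$ is constant in time. So the energy of $W$ that flows in across the cutoff equals its flux through $r=t$. Along the convergent subsequence, therefore,
$$\frac{P_j}{N_j^*}\to\pi\log2\,\sum_kk^2|\alpha_k|^2 .$$
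If this limit is zero, then $W=0$, and so $h_j=o(N_j^*)$.

It follows that $\liminf P_j/N_j^*\ge0$. It also follows that, for each $\kappa>0$ and large $j$, the inequality $h_j\ge\frac\kappa2N_j^*$ forces $P_j\gtrsim_\kappa N_j^*$. Hence
$$h_j\le C_\kappa P_j+\kappa N_j^*\qquad\text{for large }j .$$

By (2.3), the part of $b_j$ with $t>0$ is at most $C\big(H(2^j)-H(2^{j+1})\big)+O(k_j)$. The same holds for $t<0$ after reversing time. Sum these inequalities. By (6.4) and (6.5), for large $j_0$,
$$\sum_{j=j_0}^{j_1}N_j\le C_\kappa\big(A^*_{j_0}+A^*_{j_1}\big)+2\kappa\sum_{j=j_0}^{j_1}N_j^* .$$
The definition of the envelope gives
$$\sum_{j=j_0}^{j_1}N_j^*\lesssim\sum_{j=j_0}^{j_1}N_j+N_{j_0}^*+N_{j_1}^* .$$
Fix $\kappa$ small, absorb, and let $j_1\to\infty$. We get $\sum_{j\ge j_0}N_j^*\lesssim A_{j_0}^*$. By (6.5), $\sum_{j\ge j_0}k_j=o(A_{j_0}^*)$.

By (2.3), $H$ increases by at most $O(k_j)$ on $[2^j,2^{j+1}]$. Since $H(t)\to m$, we conclude that
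$$H(t)\ge m-o(A_j^*)\qquad(t\ge2^j,\ j\to\infty). \tag{6.6}$$

*Step 3: a limit of the moment of inertia.* Suppose (6.3) fails. For each $l$, let $j=j(l)$ maximize $A_j\,2^{3\min(j,l)/2}$, and put $a=A_j$. As $l\to\infty$ we have $j\to\infty$ and $2^{3j/2}a\to\infty$. Also
$$A_i\le a\,\max\big(1,2^{3(j-i)/2}\big)\qquad(i\ge0). \tag{6.7}$$
So $A_j^*\lesssim a$.

Apply Step 1 with $\mu_j^2=a$. From now on, $\phi$ denotes the rescaled maps. We take $n(j)$ so large that the energy and the quantities in Step 1 differ from their limits by $o(a)$.

The limit $W$ satisfies $\int_{r<1}r^2|\partial W(1)|^2dx<\infty$. Each nonzero mode in (5.3) violates this, so $W=0$. Thus the energy on compact sets off the axis is $o(a)$, locally uniformly in time. In particular,
$$\int\chi\,r^3e\,dx=o(a). \tag{6.8}$$

Use (6.1) with $R=1$. Along a subsequence, $a^{-1}I_1$ converges locally uniformly to a convex function $I\ge0$. In the sense of distributions,
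$$a^{-1}V_1\to I',\qquad 2a^{-1}\int\chi|\partial_t\phi|^2dx\to I'' .$$
Also $a^{-1}\int_{r>1}e\,dx$ converges to a number $e_\infty\ge0$ that is independent of $t$. The definition of $a$ gives
$$\sup_{|t|\le1}I(t)+e_\infty=1. \tag{6.9}$$
By (6.7), $I(0)\le R^2\cdot R^{-3/2}$ for every dyadic $R<1$. So $I(0)=0$.

Expand $1/\rho$ in powers of $r$, and use (2.2) and (6.8). For $t>0$, in the sense of distributions,
$$\frac1a\Big(\int\chi(x/t)\,T(\partial_t,S/\rho)\,dx-m\Big)\to-e_\infty+\frac{I-tI'}{2t^2}.$$
This limit is nonnegative by (6.6). But convexity and $I(0)=0$ give $I\le tI'$. Therefore $e_\infty=0$, and $I(t)=ct$ for $t>0$, with $c\ge0$.

*Step 4: Sundman's inequality.* Use (2.1) with $X=\chi\,r^2\,x\cdot\nabla$. By (6.8), in the sense of distributions in $t$,
$$\int\chi\,r^2\big(2|\partial_t\phi|^2+|\partial_r\phi|^2-r^{-2}|\partial_\theta\phi|^2\big)dx=o(a).$$
Hence $\int\chi\,|x\cdot\nabla\phi|^2dx\le I_1+o(a)$ in the same sense. Expand the inequality
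$$a^{-1}\int\chi\,|2t\,\partial_t\phi+x\cdot\nabla\phi|^2dx\ge0$$
and pass to the limit. This gives
$$2t^2I''-2tI'+I\ge0 .$$
For $I=ct$ it says $c\le0$. So $I=0$ for $t>0$, and by time reversal also for $t<0$. This contradicts (6.9) and proves (6.3). ∎

## 7. Proof of Theorem 1

**Proposition 12.** Let $\phi_n$ be smooth wave maps of bounded energy on a fixed neighbourhood of the origin, with $\partial_t\phi_n\to0$ in $L^2$.

1. For every $\lambda_n\to0$, we have $\partial_t[\phi_n(\lambda_n\cdot)]\to0$ in $L^2_{\rm loc}$.
2. Let $r_n<R_n\to0$. Suppose the energy at time $0$ in $R<r<2R$ tends to zero uniformly for $r_n\le R\le R_n$. Then the energy in $r_n<r<R_n$ tends to zero.

*Proof.* We may pass to subsequences throughout. Call a scale *axial, with mass $m$,* if the rescaled maps have $\partial_t\phi_n\to0$ in $L^2_{\rm loc}$ and $e_n(t)\,dx\rightharpoonup m\delta_0$ for all $t$. They then form a self-similar cone sequence, so $m\in4\pi\mathbb Z$ by (K4).

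Suppose $\partial_t\phi_n\to0$ at some scale. Since $\partial_te=\operatorname{div}(\partial_t\phi\cdot\nabla\phi)$, the limiting energy measure is independent of $t$. Shrink the scale by a factor that tends to infinity slowly. The result is an axial scale, whose mass is the atom of that measure at $0$. Statement (1) holds at all intermediate scales.

We now show how to descend from an axial scale with mass $m>0$. Normalize it to $1$ and cut the data at time $0$ in $1<r<2$, keeping the interior. By (K1) and finite speed of propagation, we obtain classical wave maps on $|t|\le1/4$. They are unchanged near the origin, and their energies tend to $m$.

For fixed $R\le1/4$ we have $A[\phi_n](R)\to0$. For fixed $n$, $A[\phi_n](R)$ tends to the total energy as $R\to0$. Fix a small $\alpha>0$, and let $\lambda_n$ be the largest $R\le1/4$ with $A[\phi_n](R)=\alpha$. Then $\lambda_n\to0$. Rescale $\lambda_n$ to $1$ and put $\tau_n=1/(4\lambda_n)$. Now
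$$A[\phi_n](1)=\alpha,\qquad A[\phi_n](R)\le\alpha\quad(1\le R\le\tau_n).$$

**Claim.** Let $1\ll R_n\ll\tau_n$. Suppose that, for every $K$, the energy at time $0$ in $R_n/K<r<KR_n$ tends to zero. Then $A[\phi_n](R_n)\to0$.

To prove this, rescale by $R_n$. If $K_n\to\infty$ slowly, the flux through $r=t+1/K_n$ for $0\le t\le K_n/3$ tends to zero. After a time shift of size $o(1)$, we therefore have a cone sequence with $\mathcal E\le m$.

At time $t$, all but $\alpha^{1/3}+o(1)$ of the energy lies in $r<\alpha^{1/3}t$. There, $T(\partial_t,S/\rho)\ge(1-\alpha^{1/3})e$. For small $\alpha$ this gives $m-4\pi<\mathcal M\le m$. By Lemma 4, $\mathcal M\equiv m=\sum m_i$.

The total energy is $m$, so $\sum m_i(1-|\ell_i|^2)^{-1/2}\le\sum m_i$. Hence all the energy concentrates on the axis for $t>0$. The same holds for $t<0$. This proves the Claim.

Let $A_j=\lim_nA[\phi_n](2^j)$. The limiting energy measure at time $0$ is finite. So the Claim applies to $R=2^j$ and $n=n(j)$, provided $n(j)$ grows fast enough. It gives $A_j\to0$. This has three consequences.

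- The energy at time $0$ in $r>K$ is asymptotically small when $K$ is large.
- The Claim therefore applies to all $1\ll R_n\ll\tau_n$. By (6.2), statement (1) holds at these scales.
- By Proposition 11, statement (1) also holds at the scale $\lambda_n$.

At the scale $\lambda_n$, the limiting energy measure is static and has total mass $m$. The integral of $\min(r^2,1)$ against it equals $\alpha$. So its atom at $0$ is less than $m$, and the next axial scale has mass at most $m-4\pi$.

After finitely many steps we reach an axial scale of mass zero. Below that scale, both statements are trivial. This proves (1).

We have also found finitely many scales $\lambda_n^i$ with the following property. The energy at time $0$ in $B_{1/K}$, outside the annuli $\lambda_n^i/K<r<K\lambda_n^i$, is asymptotically small when $K$ is large. For fixed $K$, these annuli meet only boundedly many dyadic annuli. This proves (2). ∎

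*Proof of Theorem 1.* If $T_+=\infty$, a time translation puts us in the global case of Section 3. By Proposition 8, $\partial\phi-\partial w\to0$ in $L^2(r>\gamma t)$. The energy of $w$ in $r<\gamma t$ tends to zero.

If $T_+<\infty$, then (K1) and finite speed of propagation show that $\phi$ extends smoothly to $t=T_+$ away from finitely many points $z_i$. Each of these concentrates a definite amount of energy in its backward cone. By Fatou's lemma, $\partial\phi(T_+)\in L^2$.

Move one such point to the origin and reverse time, so that we are in the blow-up case. For $t<s'$, the energy at time $t$ in $t<r<s$ is at most the energy at time $s'$ in $s'<r<s'+s$. With $s'$ fixed, this is small when $s$ is small. By Proposition 8, the energy in $\gamma t<r<t$ tends to zero. In particular $M>0$.

In both cases it remains to decompose $\phi_n=\phi(t_n\cdot)$ at time $1$, on the disc $r\le\gamma$. By Proposition 5 and (K4), the energy there concentrates on finitely many rays.

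Let $x_n\to\ell_i$. Translate $(1,x_n)$ to the origin and pass to the rest frame of the ray. Since $S\phi_n\to0$ and the energy concentrates on the ray, Proposition 12 applies. Thus every frame whose centres tend to $\ell_i$ is stationary, with velocity $\ell_i$.

Statement (2) of Proposition 12 also holds on the original time slice, after changing the radii by bounded factors. Indeed, an annulus about the origin in either slice lies in the domain of dependence of a comparable annulus in the other.

Choose the family $(x_n^j,\lambda_n^j,Q_j)$ as in (F), and put
$$\mathcal Z_n=\partial\phi_n(1)-\sum_jQ_j[x_n^j,\lambda_n^j].$$
By (F), the $L^2$ norm of $\mathcal Z_n$ on $B(x,d_n(x)/2)\cap B_\gamma$ tends to zero, uniformly in $x$.

Consider the finitely many numbers $1$, $\lambda_n^j$ and $|x_n^j-x_n^k|$. For fixed $K$, the set where $d_n(x)$ is within a factor $K$ of one of them is covered by $O_K(1)$ of the balls above. So $\mathcal Z_n\to0$ on this set. The same remains true for some $K=K_n\to\infty$.

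The rest of the disc lies in boundedly many annuli about the points $x_n^j$. Every radius in these annuli is incomparable with all the numbers above. By (F), the dyadic pieces of these annuli have energy tending to zero uniformly. By Proposition 12(2), their total energy tends to zero. The energy of each rescaled soliton on them also tends to zero.

Hence $\mathcal Z_n\to0$ in $L^2(B_\gamma)$. The solitons have vanishing energy outside $B_\gamma$. Comparing energies on each ray gives $\sum_jm(Q_j)=\sum_im_i=M$, which does not depend on the sequence. Undoing the rescaling, and the time reversal if $T_+<\infty$, completes the proof. ∎
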